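\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\bo}{\partial M}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\title[Local minimal fillings]{Every simple manifold is a strict local minimal filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Consider a smooth compact Riemannian manifold $(M,g)$ of dimension $n\ge2$ with boundary, and let $\rho$ be its distance function. A \textit{filling} of $(M,g)$ is a smooth compact connected Riemannian manifold $(M',g')$ with $\partial M'=\bo$ whose distance function $\rho'$ satisfies
\begin{equation}\label{fill}
\rho'(x,y)\ge \rho(x,y),\qquad x,y\in\bo .
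\end{equation}
Its topology is arbitrary, and it need not be orientable. One calls $(M,g)$ a \textit{strict minimal filling} if every filling has $\Vol M'\ge\Vol M$, with equality only when the two are isometric by a map fixing $\bo$. This notion goes back to Gromov \cite{Gromov}. Burago and Ivanov \cite{BI1} conjectured that all \textit{simple} manifolds, defined below, are strict minimal fillings. Their conjecture contains that of Michel \cite{Michel}, which says that a simple metric is determined by the travel times $\rho|_{\bo\times\bo}$, because those times determine the volume.

Most known results in higher dimensions either put geometric restrictions on $g$, or are local in a strong topology: they need $g'$ to be close to $g$ together with many derivatives. We prove here the local form of both conjectures at every smooth simple metric, with no control of the curvature or the topology of $M'$. It is enough that $M'$ be close to $M$ in the Gromov--Hausdorff sense, and in fact only one half of that condition is needed. We also obtain a Lipschitz stability estimate for the nonlinear travel time problem. The global conjectures are not proved here.

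The linearization of the travel times is the ray transform
\[
If(\gamma)=\int f_{ij}(\gamma(t))\dot\gamma^i(t)\dot\gamma^j(t)\,\d t
\]
of symmetric 2-tensors over maximal geodesics. It is \textit{s-injective} if each $f\in L^2(M)$ with $If=0$ is the symmetrized covariant derivative $d^sw$ of a 1-form $w\in H^1_0(M)$. We reduce the nonlinear statements to this property, and then establish it for all smooth simple metrics.

\section{Main Results}
\begin{definition}
The manifold $(M,g)$ is simple when $\bo$ is strictly convex and, for every $x\in M$, the exponential map at $x$ is a diffeomorphism from its domain onto $M$.
\end{definition}

Strict minimality is known for simple metrics close to a flat, a hyperbolic, or a negatively curved symmetric one \cite{BI1,BI2,Ruan}; see also \cite{Bands} for thin domains. For $n=2$ the volume inequality holds when $M'$ is a disk \cite{Iv1}. For a general simple metric, Ivanov \cite{Iv2} proved the volume inequality, without the equality case, when $M'=M$ and $g'$ lies in a $C^\infty$ neighborhood of $g$. A local result with the equality case was obtained earlier under a curvature condition in \cite{CDS}.

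Michel's conjecture is true for $n=2$ \cite{PU}, and for $n\ge3$ if there is a strictly convex foliation \cite{SUV2}. Such a foliation may fail to exist on a simple manifold \cite{Amar,Lam}. A recent account of the problem can be found in \cite{Yi}. Stefanov and Uhlmann \cite{SU} proved local uniqueness in $C^k$, $k\gg1$, near each simple metric with an s-injective $I$, and the estimate
\begin{equation}\label{holder}
\|\pi^*g-g'\|_{C^2(M)}\le C\|\rho'-\rho\|_{C(\bo\times\bo)}^{\mu},\qquad \mu<1,
\end{equation}
with a diffeomorphism $\pi$ fixing the boundary. Here $C$ depends on an a priori bound for $g'$ in $C^k$, and $k$ depends on $\mu$. In the linear problem, Stefanov \cite{St} showed that s-injectivity implies a sharp Lipschitz estimate which requires no a priori bound. S-injectivity has been established under curvature bounds \cite{Sh}, for analytic and generic simple metrics \cite{SU}, on simple surfaces (see \cite{PSU}), and under the foliation condition \cite{SUV1}.

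We will measure closeness in the following one-sided way.

\begin{definition}
A filling $(M',g')$ $\eps$-dominates $(M,g)$ if there is a map $\psi:M'\to M$, not necessarily continuous, equal to the identity on $\bo$, such that
\[
\rho(\psi(y),\psi(y'))\le\rho'(y,y')+\eps,\qquad y,y'\in M'.
\]
\end{definition}

This holds if $M'$ is sufficiently close to $M$ in the Gromov--Hausdorff sense, relative to the boundary. It also holds if $M'=M$ and $g'\ge(1-\delta)g$ with $\delta$ small. For $\eps\ge\operatorname{diam}M$ it holds for every filling. Our main result is the following.

\begin{theorem}\label{thm_1}
Let $(M,g)$ be smooth and simple. There are $\eps>0$ and $C>0$ such that, for every filling $(M',g')$ that $\eps$-dominates $(M,g)$:

(a) $\Vol M'\ge\Vol M$, and in the case of equality there is an isometry $M'\to M$ fixing $\bo$.

(b) There is a $C$-Lipschitz map $\pi$ of $M'$ onto $M$, fixing $\bo$, with
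\begin{equation}\label{main}
\|\pi^*g-g'\|_{L^2(M',g')}^2+\Vol\{x;\ \#\pi^{-1}(x)>1\}\le C(\Vol M'-\Vol M).
\end{equation}
\end{theorem}

The number $\eps$ comes from a compactness argument and is not explicit. The Burago--Ivanov conjecture asserts that (a) holds with any $\eps$.

It follows that the boundary travel times determine any simple metric once it is known roughly, for instance from finitely many inaccurately timed interior sources.

\begin{corollary}\label{cor_1}
Let $(M,g)$ be smooth and simple. There are $\delta>0$ and points $x_1,\dots,x_k\in M$ with the following property. Let $(M',g')$ be simple, with $\partial M'=\bo$ and $\rho'=\rho$ on $\bo\times\bo$. Then the two manifolds are isometric by a map fixing $\bo$, provided that one of these conditions holds:
\begin{enumerate}
\item[(a)] $M'=M$ and $g'\ge(1-\delta)g$;
\item[(b)] there are $y_1,\dots,y_k\in M'$ with $|\rho'(y_j,z)-\rho(x_j,z)|\le\delta$ for all $j$ and all $z\in\bo$.
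\end{enumerate}
\end{corollary}

The same method gives an estimate with exponent one which, unlike \eqref{holder}, assumes no bound on the derivatives of $g'$.

\begin{theorem}\label{thm_2}
Let $(M,g)$ be smooth and simple, and let $K$ be a compact subset of its interior. There are $\eps,C>0$ with the following property. Let $g'$ be a smooth simple metric on $M$, equal to $g$ outside $K$, and assume that
\[
\|\rho'-\rho\|_{C(M\times M)}+\|\rho'-\rho\|_{C^2(\bo\times\bo)}\le\eps .
\]
Then there is a smooth map $\pi:M\to M$, equal to the identity near $\bo$, with
\begin{equation}\label{lip}
\|\pi^*g-g'\|_{L^2(M,g')}+\Vol\{x;\ \#\pi^{-1}(x)>1\}^{1/2}\le C\|\rho'-\rho\|_{H^1(\bo\times\bo)} .
\end{equation}
\end{theorem}

Within a conformal class, estimates of this type are due to Mukhometov \cite{Mu}. As there, the norm on the right is half a derivative stronger than the optimal one for the linear problem. Both theorems rest on the next one, which also makes the estimate of \cite{St} valid for all smooth simple metrics.

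\begin{theorem}\label{thm_3}
The transform $I$ is s-injective on every smooth simple manifold.
\end{theorem}

From \cite{BI1}, see also \cite{BCG}, we take the embedding of $M$ by distance functions, the projection onto its image, and the vanishing of the first variation of the Jacobian. The second variation has a term of the wrong sign, which is small for almost flat metrics but not in general. What is new is Lemma~\ref{lem_1}: after integration, this term is negligible because of s-injectivity. The passage from an infinitesimal statement to a weak neighborhood is in the spirit of White's theorem on minimal submanifolds \cite{White}.

Theorem~\ref{thm_3} is proved by unique continuation in the space of geodesics, as in the support theorem of \cite{KS} for analytic metrics. We replace analyticity of $g$ by analyticity in the velocity, which comes from a weighted Pestov identity, cf.\ \cite{Sh,PS}. Expansions in the slope of a line, and complex directions, were used in the Euclidean plane in \cite{Strichartz,Novikov}.

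\section{Proofs.}
We identify vectors and covectors by the metrics. Simple manifolds are balls, so we use one global chart. The letters $c$, $C$ denote positive constants, and auxiliary notation is not carried from the first two subsections to the last two. The proof of Theorem~\ref{thm_3} does not use the other results.

\subsection{Proof of Theorem~\ref{thm_1} and Corollary~\ref{cor_1}}
We begin with a construction that will also serve for Theorem~\ref{thm_2}. Let $(M_1,g)$ be simple, let $M_0$ be a compact smooth domain in its interior, and put $S=\partial M_1$. For $p\in S$ set $\rho_p=\rho(\cdot,p)$ and $v_p=\nabla\rho_p$. If $x$ is an interior point, then $p\mapsto v_p(x)$ is a diffeomorphism of $S$ onto the unit sphere at $x$. Let $\d\mu_x=\lambda(x,p)\,\d p$ be the pull-back of the normalized measure on that sphere. In the coordinates $(x,p)$ on the unit sphere bundle, the geodesic vector field is $X=v_p\cdot\partial_x$. Thus, by symmetry and by Liouville's theorem,
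\begin{equation}\label{liou}
n\int v_p\otimes v_p\,\d\mu_x=\mathrm{Id},\qquad \operatorname{div}_x(\lambda v_p)=0 .
\end{equation}

Let $N$ be a compact connected $n$-manifold with a piecewise smooth metric $g'$. Assume that a neighborhood of $\partial N$ is identified with a neighborhood of $\partial M_0$ in $M_0$. Let $F_p(y)$ be continuous on $N\times S$ and Lipschitz in $y$, with
\begin{equation}\label{F}
|\d F_p|\le2,\qquad F_p=\rho_p\ \text{near }\partial N,\qquad \sup_{y\in N}\,\min_{x\in M_0}\,\max_{p\in S}|F_p(y)-\rho_p(x)|\le\eps .
\end{equation}
The constants below depend only on $(M_1,g)$ and $M_0$, and $\eps$ is small.

The map $x\mapsto\rho_\bullet(x)$ is an isometric embedding into $C(S)$. By \eqref{liou} and the implicit function theorem, for $f\in C(S)$ close to the image of $M_0$ the equation $\int(f(p)-\rho_p(x))v_p\,\d\mu_x=0$ has a unique solution $x$ with $\rho_\bullet(x)$ close to $f$, and it depends smoothly on $f$. Taking $f=F_\bullet(y)$ we get a $C$-Lipschitz map $\pi$ of $N$ into a $C\eps$-neighborhood of $M_0$. It is the identity near $\partial N$, and
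\begin{equation}\label{gauge}
\phi_p:=F_p-\rho_p\circ\pi\quad\text{satisfies}\quad |\phi_p|\le C\eps,\qquad \int\phi_p v_p\,\d\mu=0 .
\end{equation}
Here and below $v_p$, $\lambda$, $\mu$ are evaluated at $\pi(y)$. For almost every $y$ define
\begin{gather*}
A=\d\pi,\qquad B=-n\int\phi_p\nabla(\lambda v_p)\,\d p,\qquad L=n\int v_p\otimes\d F_p\,\d\mu,\\
\zeta_p=\d F_p-L^Tv_p,\qquad D=|L^TL-\mathrm{Id}|^2+\int|\zeta_p|^2\,\d\mu,\\
s_p=1-|\d F_p|^2,\qquad \bar s=\int s_p\,\d\mu .
\end{gather*}
These quantities are bounded, $|B|\le C\eps$, and $\operatorname{tr}B=0$ by \eqref{liou}. Differentiating \eqref{gauge}, we find
\begin{equation}\label{LA}
L=(\mathrm{Id}+B)A,\qquad \d\phi_p=\zeta_p+(BA)^Tv_p .
\end{equation}
In particular,
\begin{equation}\label{met}
|\pi^*g-g'|^2\le C(D+|B|^2).
\end{equation}

Let $1+t_i$ be the eigenvalues of $L^TL$. Since $\zeta$ is orthogonal in $L^2(\mu)$ to the linear functions of $v_p$, we have $\sum t_i=-n\bar s-n\int|\zeta_p|^2\d\mu$. On bounded intervals $\log(1+t)\le t-ct^2$. Hence $|\det L|\le\exp(-n\bar s/2-cD)$. Also $\det(\mathrm{Id}+B)=1+O(|B|^2)$, and therefore
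\begin{equation}\label{jac}
|\det A|\le e^{-n\bar s/2}-cD+C|B|^2 .
\end{equation}
The degree of $\pi$ modulo $2$ is one over the interior of $M_0$, so $\pi(N)\supset M_0$. By the area formula,
\[
m:=\int_N|\det A|-\Vol M_0=\int_{M_1}\big(\#\pi^{-1}(x)-\mathbf 1_{M_0}(x)\big)\,\d x,
\]
where the last integrand is nonnegative. Put
\[
\mathcal E=m+\int_ND,\qquad a^2=\int_N|B|^2,\qquad \|s\|_1=\int_N\int|s_p|\,\d\mu .
\]

\begin{lemma}\label{lem_1}
For each $\theta>0$ there are $\eps_\theta,C_\theta>0$ such that $a^2\le\theta\mathcal E+C_\theta\|s\|_1^2$ for all $(N,g',F)$ as above with $\eps\le\eps_\theta$.
\end{lemma}

We postpone the proof to the end of this subsection. Integrate \eqref{jac}, use the lemma with a small fixed $\theta$, and note that also $a^2\le C\eps^2\Vol N$. For all small $\eps$ we get
\begin{equation}\label{key}
c(\mathcal E+a^2)\le\int_Ne^{-n\bar s/2}-\Vol M_0+C\min\big(\|s\|_1^2,\ \eps^2\Vol N\big).
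\end{equation}

Now let $M'$ and $\psi$ be as in Theorem~\ref{thm_1}. Extend $g$ to simple manifolds $M\Subset M_0\Subset M_1$, and form $N$ by gluing the collar $M_0\setminus M$ to $M'$. Put $F_p=\rho_p$ on the collar. For $y\in M'$ put
\begin{gather*}
H_p(y)=\min_{z\in\bo}\big(\rho_p(z)+\rho'(z,y)\big),\\
F_p(y)=\min\Big\{H_p(y),\ \inf_{y'\in M'}\big(\rho_p(\psi(y'))+\eps+\rho'(y',y)\big)\Big\}.
\end{gather*}
The second entry lies between $\rho_p(\psi(y))$ and $\rho_p(\psi(y))+\eps$, and $H_p(y)\ge\rho_p(\psi(y))-\eps$. By \eqref{fill}, $H_p=\rho_p$ on $\bo$, hence $F_p=\rho_p$ there. Thus \eqref{F} holds, and moreover $|\d F_p|\le1$. So $0\le s_p\le1$, and
\[
\int_Ne^{-n\bar s/2}-\Vol M_0\le\Vol M'-\Vol M-c\|s\|_1 .
\]
If $\Vol M'\le2\Vol M$, the last term in \eqref{key} is at most $C\eps\|s\|_1$ and can be absorbed. Otherwise it is at most $C(\Vol M'-\Vol M)$. In both cases,
\begin{equation}\label{def}
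\mathcal E+a^2\le C(\Vol M'-\Vol M).
\end{equation}

Fix $\kappa>0$ so that $D\le\kappa$ implies $|\det A|\ge1/2$. The map $\pi$ is the identity on the collar. Therefore the set $Z=\{y\in M';\ \pi(y)\notin M\}$ satisfies $\int_Z|\det A|\le m$, and so $\Vol Z\le C\mathcal E$. Compose $\pi|_{M'}$ with the nearest point retraction onto $M$. Then \eqref{met} and \eqref{def} give (b), and the inequality in (a).

Assume next that the volumes are equal. By \eqref{def}, $m=0$, and $D$ and $B$ vanish. Hence $A$ is isometric almost everywhere, $\pi$ is $1$-Lipschitz, and the open set $Z$ is empty. By \eqref{LA}, $\phi=0$, that is, $F_p=\rho_p\circ\pi$. Repeat the construction with $\pi$ in place of $\psi$. This gives a map $\tilde\pi$ with
\[
\rho_p\circ\tilde\pi=\min(H_p,\ \rho_p\circ\pi+\eps)\ge\rho_p\circ\pi\qquad\text{for all }p\in S.
\]
If $\tilde\pi(y)\ne\pi(y)$, this fails at the exit point $p$ of the geodesic from $\pi(y)$ through $\tilde\pi(y)$. So $\tilde\pi=\pi$, and $H_p=\rho_p\circ\pi$.

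Let $y$ be an interior point of $M'$, let $v$ be a unit vector at $x=\pi(y)$, and let $p\in S$ be the exit point of $\exp_x(tv)$. By the definition of $H_p$, there is a unit vector $j(v)$ at $y$ such that $H_p$ decreases at unit rate along $\exp_y(tj(v))$ for $0\le t\le\rho'(y,\bo)$. Since $\pi$ is $1$-Lipschitz, it maps this curve to $\exp_x(tv)$. Letting $t\to0$, we get $|j(v)-j(v')|\ge|v-v'|$. A noncontracting map between isometric compact spaces is a surjective isometry. Hence $\pi=\exp_x\circ j^{-1}\circ\exp_y^{-1}$ near $y$, with $j$ linear. So $\pi$ is a smooth local isometry on the interior of $M'$. It is injective there because $m=0$, and its image is the interior of $M$. This proves (a).

We turn to the corollary. There $\Vol M'=\Vol M$ by Santal\'o's formula, so we only need to find $\psi$. In case (a) take the identity. For (b), triangulate $M$ by simplices of diameter at most $\delta$, and let $x_j$ be the interior vertices. To a boundary vertex we associate the same point of $\partial M'$. On a simple manifold $\rho(x,x')=\max_{z\in\bo}|\rho(x,z)-\rho(x',z)|$. Thus the distances between vertices, and between the associated points of $M'$, differ by at most $2\delta$. Extend the identity of $\bo$ and the assignment $x_j\mapsto y_j$ to a continuous map $M\to M'$, one skeleton at a time, by contracting the image of the boundary of each simplex along geodesics to one of its vertices. The image of each simplex has diameter at most $3\cdot2^n\delta$. This map has degree one, so it is onto. Any right inverse $\psi$ that fixes $\bo$ shows that $M'$ $C_n\delta$-dominates $M$. This proves Corollary~\ref{cor_1}.

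\begin{proof}[Proof of Lemma~\ref{lem_1}]
If the lemma fails for some $\theta$, there is a sequence of triples $(N,g',F)$ along which
\[
\eps\to0,\qquad a>0,\qquad \mathcal E\le a^2/\theta,\qquad \|s\|_1=o(a).
\]
We omit the index, and allow the constants to depend on $\theta$.

Let $G\subset N$ be the set of points $y$ where the formulas above hold, $D(y)\le\kappa$, and $\pi^{-1}(\pi(y))=\{y\}$. Removing a null set, we may take it $\sigma$-compact. By the area formula, $\Vol G\le C$ and
\begin{equation}\label{bad}
\Vol(N\setminus G)\le\kappa^{-1}\int_ND+4m\le Ca^2 .
\end{equation}
Thus $a^2\le C\eps^2(1+a^2)$, and $a\to0$. By \eqref{LA}, $\|\d\phi\|_{L^2(N\times S)}\le Ca$.

We have no Sobolev inequality on $N$, so we transfer functions to $M_1$. We use standard facts about $BV$ functions, see \cite[Chapter~3]{AFP}. Let $f\ge0$ be Lipschitz on $N$ and vanish near $\partial N$. For $t>0$ let $E_t$ be the set of points outside $\pi(\{f=t\})$ over which $\pi|_{\{f>t\}}$ has odd degree. Its boundary lies in $\pi(\{f=t\})$. So for almost every $t$ it has finite perimeter, and its perimeter measure is dominated by $\mathcal H^{n-1}$ restricted to $\pi(\{f=t\})$. Put $\tilde f=\int_0^\infty\mathbf 1_{E_t}\,\d t$. If $f$ changes sign, apply this to its positive and negative parts and subtract. Then $\tilde f\circ\pi=f$ on $G$, $\tilde f=0$ outside $\pi(N)$, and $|\tilde f|\le2\sup|f|$. By the coarea formula, the distributional gradient satisfies
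\begin{equation}\label{BV}
|\nabla\tilde f|(U)\le C\int_{\pi^{-1}(U)}|\d f|\qquad\text{for all Borel sets }U .
\end{equation}
In particular, the restriction of $\nabla\tilde f$ to $\pi(G)$ is absolutely continuous. Its density is the approximate differential of $\tilde f$, which equals $\d f\circ A^{-1}$ almost everywhere on $\pi(G)$. By \eqref{bad}, the remaining part of $\nabla\tilde f$ has mass at most $Ca\|\d f\|_{L^2(N)}$.

Apply \eqref{BV} to $f^2$, and use the Sobolev inequality in $BV(M_1)$ and \eqref{bad}. With $q=2n/(n-1)$ we get
\begin{equation}\label{sob}
\begin{gathered}
\|f\|_{L^q(G)}^2\le C\|f\|_{L^2(N)}\|\d f\|_{L^2(N)},\\
\|f\|_{L^2(N)}\le C\big(\|\d f\|_{L^2(N)}+a\sup|f|\big).
\end{gathered}
\end{equation}
Hence $\|\phi\|_{L^2(N\times S)}\le Ca$, and then also $\|\d B\|_{L^2(N)}\le Ca$.

For $x=\pi(y)$, $y\in G$, set
\[
\Phi(x,p)=\frac{\phi_p(y)}a,\qquad\Psi(x,p)=\frac{\d\phi_p\circ A^{-1}}a,\qquad h(x)=\frac{\mathrm{Id}-AA^T}{2a},
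\]
and extend these functions by zero. They are bounded in $L^2$ and supported in a fixed compact part of the interior of $M_1$. Along a subsequence they converge weakly to $\Phi_0$, $\Psi_0$, $h_0$. The function $\tilde\phi_p/a$ differs from $\Phi(\cdot,p)$ by $O(\eps a)$ in $L^1$, and its gradient differs from $\Psi(\cdot,p)$ by a measure of mass at most $C\|\d\phi_p\|_{L^2(N)}$. Integrating in $p$ we conclude that $\Psi_0=\d_x\Phi_0$.

On $G$ we have $\d F_p=A^T(v_p+a\Psi)$, so
\[
1-s_p=\big\langle(\mathrm{Id}-2ah)(v_p+a\Psi),\ v_p+a\Psi\big\rangle .
\]
Since $ah$ is bounded, it follows that
\[
|\langle v_p,\Psi\rangle-h(v_p,v_p)|\le |s_p|/a+Ca(|\Psi|^2+|h|^2).
\]
The right side tends to zero in $L^1$. So, on the unit sphere bundle of $M_1$,
\[
X\Phi_0=h_0(v,v).
\]
As $\Phi_0$ vanishes near the boundary, $Ih_0=0$. By Theorem~\ref{thm_3}, $h_0=d^sw$ with $w\in H^1_0(M_1)$, and then $\Phi_0=\langle w,v\rangle$. But $\Phi_0$ is orthogonal to linear functions on each fiber, by \eqref{gauge}. Therefore $\Phi_0=0$.

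Finally, consider $-n\int\Phi\,\nabla(\lambda v_p)\,\d p$, which equals $(B/a)\circ\pi^{-1}$ on $\pi(G)$ and zero elsewhere. It tends to zero weakly. It differs by $o(1)$ in $L^1$ from $\tilde B/a$, defined entrywise, which is bounded in $BV$. So it tends to zero in $L^1$. It is bounded in $L^q$ by \eqref{sob}, and $q>2$, so it tends to zero in $L^2$. Thus $\int_G|B|^2=o(a^2)$, while $\int_{N\setminus G}|B|^2\le C\eps^2a^2$. This contradicts the definition of $a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_2}}
We use the construction above with $M_1=M$. Choose $M_-\Subset M_0\Subset M$ by removing thin normal collars of $S=\bo$, with $K$ in the interior of $M_-$. A geodesic that leaves $M_-$ does not return to it. Let $r=\rho'-\rho$ on $S\times S$. This function is smooth, and it vanishes on the endpoints of the geodesics that miss $M_-$, in particular near the diagonal. Put $w(x,p)=\rho'(x,p)-\rho(x,p)$. Take
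\[
N=(M_0,g'),\qquad F_p=\rho_p+\chi w,
\]
where $\chi=1$ near $M_-$ and $\chi=0$ near $\partial M_0$. Then $s=0$ on $M_-$.

Let $x\in M_0\setminus M_-$. If the segment from $p$ to $x$ in one of the two metrics misses $M_-$, then the two segments coincide and $w=0$, $\d_xw=0$. Otherwise let $q$, $q'$ be the exit points of the $g$- and $g'$-geodesics from $p$ through $x$. Beyond $x$ both are $g$-geodesics outside $M_-$, and they meet $S$ at angles bounded from below. We claim that
\begin{equation}\label{collar}
|\d_xw|\le C|\d r(p,q)|,\qquad w=r(p,q)+O(|\d r(p,q)|^2).
\end{equation}
Indeed, the tangential parts of $\nabla\rho'(\cdot,p)$ and $v_p$ at $q'$ differ by at most $b=|\d r(p,q')|$, which is small. So these outward unit vectors differ by $O(b)$. Flow both of them back along $g$-geodesics for the time $\rho(x,q')$. We find that $(x,\nabla\rho'(x,p))$ is within $Cb$ of the graph of $v_p$. Hence $|\d_xw|\le Cb$ and $|q-q'|\le Cb$. Then $b\le|\d r(p,q)|+C\eps b$, which gives the first claim. The second one follows from the triangle inequalities $r(p,q)\le w\le r(p,q')$.

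In particular, \eqref{F} holds. On $M_0\setminus M_-$ we have $2Xw+|\d_xw|^2=0$, and so
\[
s_p=-2wX\chi+O(w^2+|\d_xw|^2).
\]
Also $|\pi(x)-x|\le C\|w(x,\cdot)\|_{L^2(S)}$ there, so that replacing $\mu_{\pi(x)}$ by $\mu_x$ changes $\bar s$ by a quadratic term. Let $\nu$ be the Liouville measure on the space of geodesics, viewed as a measure on $S\times S$ and divided by the volume of the unit sphere. By Santal\'o's formula and \eqref{collar},
\begin{equation}\label{sbar}
\int_N\bar s=2\int r\,\d\nu+O(\|r\|_{H^1}^2),\qquad \|s\|_1^2+\int_N\bar s^2\le C\|r\|^2_{H^1}.
\end{equation}

The measure $\nu$ is a constant multiple of $(\d_p\d_q\rho)^{n-1}$. Let $\nu_t$ be given by the same expression with $\rho+tr$ in place of $\rho$, and let $V(t)=\int(\rho+tr)\,\d\nu_t$. By Santal\'o's formula, $V(0)$ and $V(1)$ are the volumes of $g$ and $g'$. Integration by parts gives $V'(t)=n\int r\,\d\nu_t$, and shows that $V''(t)$ is a constant multiple of
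\[
\int\d_pr\wedge\d_qr\wedge\big(\d_p\d_q(\rho+tr)\big)^{n-2}.
\]
Therefore $\Vol N-\Vol M_0=n\int r\,\d\nu+O(\|r\|^2_{H^1})$. By \eqref{sbar}, the terms linear in $r$ on the right of \eqref{key} cancel, and we get $\mathcal E+a^2\le C\|r\|^2_{H^1}$. The map $\pi$ is smooth because $F$ is. Extend it by the identity outside $M_0$. Then \eqref{lip} follows from \eqref{met}.

\subsection{Proof of Theorem~\ref{thm_3}}
From now on $X$ is the geodesic vector field on the whole tangent bundle. The following local statement is proved in the next subsection.

\begin{proposition}\label{pr_1}
Let $g$ be a smooth metric, and let $u$, $Y$ be smooth real functions near a point $z_0=(x_0,v_0)$ of the tangent bundle, $v_0\ne0$. Assume that $Xu$ is a polynomial in $v$ of degree at most two, and that
\[
XY=0,\qquad Y(z_0)=0,\qquad\partial_vY(z_0)=0,\qquad\partial_xY(z_0)\ne0 .
\]
If $Y>0$ on $\supp u\setminus\{z_0\}$, then $\partial_v^2u=0$ near $z_0$.
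\end{proposition}

Let $f\in L^2(M)$ be real with $If=0$, and extend it by zero to a simple $M_1\Supset M$. Write $f=f^s+d^sw$ with $f^s$ divergence free and $w\in H_0^1(M_1)$. The parametrix for $I^*I$ recovers $f^s$ in the interior of $M_1$ up to a smooth term \cite{SU,St}, so $f^s$ is smooth there. Outside $M$ we have $d^sw=-f^s$. The second derivatives of $w$ are linear combinations of the first derivatives of $d^sw$, up to lower order terms. Hence the restriction of $w$ to the exterior of $M$ is smooth up to $\bo$. Subtracting from $w$ a smooth extension of this restriction, we see that $f$ differs by an element of $d^sH^1_0(M)$ from a tensor that is smooth on $M_1$ and supported in $M$. So we may assume that $f$ is such a tensor.

Let $u(x,v)$, $v\ne0$, be the integral of $f(\dot\gamma,\dot\gamma)$ over the negative times, along the geodesic with initial velocity $v$. Then $u$ is smooth and positively homogeneous of degree one, $Xu=f(v,v)$, and $u=0$ for $x\notin M$. It is enough to show that $\partial_v^2u=0$, since then $u=\langle w(x),v\rangle$ and $f=d^sw$.

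Let $\Omega$ be the interior of $\{\partial_v^2u=0\}$. The unit speed geodesics through the interior of $M_1$ form a connected manifold. Those whose velocity vectors all lie in $\Omega$ form an open subset $\mathcal O$, which contains the geodesics that miss $M$. Suppose that $\mathcal O$ is not everything. Then it contains a coordinate ball with a boundary point $\gamma_0\notin\mathcal O$. Write the ball as $\{\beta<0\}$, with $\d\beta\ne0$ at $\gamma_0$, and view $\beta$ as a first integral, homogeneous of degree zero. Put $z(t)=(\gamma_0(t),\dot\gamma_0(t))$. The Hamiltonian field of $\beta$ commutes with $X$, so $J(t)=\partial_v\beta(z(t))$ is a nontrivial Jacobi field. By simplicity it has at most one zero.

Suppose $J(t)\ne0$. In a suitable neighborhood of $z(t)$ the fibers of $\{\beta<0\}$ are nonempty and connected. So $u=\langle w(x),v\rangle$ on them, with a smooth $w$, and $f=d^sw$ near $\gamma_0(t)$. Thus $u-\langle w,v\rangle$ is a first integral near $z(t)$ that vanishes where $\beta<0$. For $t'$ close to $t$, we have $z(t')\in\Omega$ if and only if this first integral vanishes near $z(t')$. That condition does not depend on $t'$. Since both ends of $\gamma_0$ are outside $M$, we get $z(t)\in\Omega$ whenever $J(t)\ne0$. Hence $J$ has a zero, say at $t=0$, and $z_0=z(0)\notin\Omega$.

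Let $\beta_1$ be the squared coordinate distance to $\gamma_0$ in the space of geodesics. Adding a large multiple of $\beta_1$ to $\beta$, we may assume that near $z_0$ the function $\beta$ has a positive definite Hessian in the direction of $v$. Let $\varrho(x)$ be its local minimum over the directions, attained at $v_*(x)$, and put
\[
u_*(x,v)=u(x,v)-\langle\partial_vu(x,v_*(x)),v\rangle .
\]
The fibers of $\{\beta<0\}$ are connected, and contain $v_*(x)$ when they are nonempty. So $u_*=0$ where $\beta<0$, and the polynomial $Xu_*$ vanishes where $\varrho<0$. By the preceding paragraph, $u_*=0$ near $z(\pm t_1)$ for small $t_1>0$.

We have $\varrho(\gamma_0(0))=0$ and $\varrho(\gamma_0(t))\le-c|J(t)|^2\le-c't^2$. Hence $\varrho$ is strictly concave along the geodesics close to $z_0$. So a point near $z_0$ where $\varrho<0$ can be joined by the flow, within $\{\varrho<0\}$, to a point near $z(t_1)$ or $z(-t_1)$. It follows that, near $z_0$,
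\[
\supp u_*\subset\{\varrho\ge0\}\subset\{\beta\ge0\}.
\]
Proposition~\ref{pr_1} applies to $u_*$ and $Y=\beta+\beta_1+(|v|^2-1)^2$. It gives $z_0\in\Omega$, a contradiction. This proves Theorem~\ref{thm_3}.

\subsection{Proof of Proposition~\ref{pr_1}}
We work on the space of triples $z=(x,v,e)$, where $v$, $e$ are tangent vectors at $x$, with its natural volume. Let $T$ and $E$ be the vector fields that move $x$ with velocity $v$ and $e$, respectively, and transport both vectors in parallel. Let $V=e\cdot\partial_v$. These three fields preserve the volume and $|e|$. A direct computation gives
\[
[V,T]=E,\qquad[V,E]=0,
\]
while $[T,E]$ is a combination of $\partial_v$ and $\partial_e$ with coefficients given by the curvature. Set $u_k=V^ku/k!$, a homogeneous polynomial of degree $k$ in $e$. Then
\begin{equation}\label{chain}
Vu_k=(k+1)u_{k+1},\qquad\partial_eu_{k+1}=\partial_vu_k,\qquad Tu_k+Eu_{k-1}=0\quad(k\ge3).
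\end{equation}
The last relation is the only place where the assumption on $Xu$ is used. For small $c_0>0$ the set $\supp u\cap\{Y\le c_0\}$ is compact, and it shrinks to $z_0$ as $c_0\to0$.

\medskip
\textit{Step 1. The $u_k$ grow at most exponentially.} In this step $|e|=1$. Choose a function $\theta(x)$ with $\theta(x_0)=0$ and $X\theta(z_0)$ large, and solve $X\vartheta=\theta$ near $z_0$. Put
\[
\chi=(c_0-Y)_+e^{\vartheta},\qquad W=E-\theta V,\qquad Q_k=\int\big(|Vu_k|^2+|Wu_k|^2\big)\chi^{2k+2}.
\]
Note that $[V,W]=0$ and that $W$ preserves the volume. Fix $k\ge3$. Norms, scalar products and adjoints refer to the weight $\chi^{2k+2}$. The operator $T_k=T+(k+1)\theta$ is skew-symmetric. Write $\phi=u_k$ and $\psi=u_{k-1}$, so that $V\psi=k\phi$. From \eqref{chain} we get $(T+k\theta)\phi=-W\psi$, and then
\begin{align*}
T_kV\phi&=-(k+1)W\phi,\\
T_kW\phi&=-W^2\psi+2\theta W\phi-(T\theta-\theta^2)V\phi+[T,E]\phi-(E\theta)V\psi .
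\end{align*}
The identity $(T_kV\phi,W\phi)+(V\phi,T_kW\phi)=0$ becomes
\begin{multline}\label{pestov}
\|W\phi\|^2-2(\theta V\phi,W\phi)+\big((T\theta-\theta^2)V\phi,V\phi\big)\\
+\frac1k\Big(\|VW\psi\|^2+(V^2\psi,W^2\psi)\Big)
=\big(V\phi,\ [T,E]\phi-(E\theta)V\psi\big).
\end{multline}

For $P_1,P_2\in\{V,W\}$, the commutator $[P_1,P_2^*]$ is multiplication by $-(2k+2)P_1P_2\log\chi=O(k\chi^{-2})$. Hence
\[
0\le\|(V^*W+W^*V)\psi\|^2=2\|VW\psi\|^2+2(V^2\psi,W^2\psi)+O(kQ_{k-1}).
\]
So the term with the factor $1/k$ in \eqref{pestov} is at least $-CQ_{k-1}$. A homogeneous polynomial $P$ of degree $k$ satisfies $\|\partial_eP\|\le Ck\|P\|$ in $L^2$ of the sphere. By \eqref{chain}, this gives
\[
\|[T,E]\phi\|\le C_0(\|V\phi\|+\|V\psi\|),
\]
with $C_0$ independent of $k$ and $\theta$. Take $X\theta(z_0)=C_0+3$. Then take $c_0$ so small that $|\theta|\le1/2$ and $T\theta\ge C_0+2$ on the supports of the integrands. Now \eqref{pestov} yields $Q_k\le CQ_{k-1}$.

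Consequently, the $L^2$ norms of $u_k$, $Tu_k$, $Eu_k$, $\partial_vu_k$, $\partial_eu_k$ over $\{Y\le c_0/2,\ |e|\le2\}$ are at most $C^{k+1}$. Define the Borel transform
\[
U(z,\eta)=\sum_{j\ge0}u_{j+2}(z)\frac{(i\eta)^j}{j!}.
\]
There are $R>0$ and $b(z)\in L^2$ such that $U$, the derivatives of $U$ just listed, and their first derivatives in $\eta$, are entire in $\eta$ and bounded by $b(z)e^{R|\eta|}$. By \eqref{chain},
\begin{equation}\label{borel}
\mathcal LU:=(-i\partial_\eta T+E)U=0,\qquad\partial_\eta\partial_eU=i\partial_vU .
\end{equation}

\medskip
\textit{Step 2. The function $U$ is tempered on the real axis.} Choose a unit vector $e_0(x,v)$, parallel along the geodesic flow, with $e_0\cdot\partial_xY>0$ at $z_0$. Put $Z=Y+|e-e_0|^2$, so that $TZ=0$. Fix a small $c_1\le c_0/2$. All integrals in $z$ are now taken over
\[
\mathcal K=\{z;\ (x,v)\in\supp u,\ Z<c_1\}.
\]
This set is relatively compact, and on it $Z\ge0$ and $EZ\ge c>0$.

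Let $\Lambda\ge1$ be a constant, to be fixed below, and let $\tau\ge1$. For $\eta\ge1$ define
\[
\sigma=\frac{e^{\Lambda Z}}{\tau(c_1-Z)^4},\qquad \ell=\frac{\d\log\sigma}{\d Z}=\Lambda+\frac4{c_1-Z},\qquad\omega=\frac{e^{-2\sigma^2\eta^2}}{\sigma\eta}.
\]
The norm $\|\cdot\|$ is that of $L^2(\mathcal K\times(1,\infty),\,\omega\,\d z\,\d\eta)$. The weight vanishes to infinite order at $Z=c_1$, and all norms below are finite. The constants $C$ do not depend on $\Lambda$ or $\tau$, while those in $O(\tau)$ may depend on $\Lambda$. We have $\ell^2/\sigma=O(\tau)$, and this makes all boundary terms at $\eta=1$ of size $O(\tau)$. The integrations by parts are justified by performing them on the partial sums of $U$ and passing to the limit.

We need two auxiliary estimates. Fix $z$, and let $G$ be holomorphic in $\operatorname{Re}\eta>0$, with $|G|+|G'|\le be^{R|\eta|}$ for $\operatorname{Re}\eta\ge1$. We claim that
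\begin{equation}\label{bern}
\int_1^\infty\big(|G'|^2+\sigma^4\eta^2|G|^2\big)\omega\,\d\eta\le C\int_1^\infty|G|^2\omega\,\d\eta+\frac{Cb^2}\sigma .
\end{equation}
For the second term this is clear where $\sigma^2\eta\le2R$. Elsewhere its integrand is at most $b^2\sigma^3\eta e^{-\sigma^2\eta^2}$, whose integral is at most $Cb^2/\sigma$. For the first term let $H=\omega^{1/2}G$, and let a hat denote the Fourier transform of the restriction to $(1,\infty)$. For $|\xi|\le4R$ we use $|\widehat{H'}(\xi)|\le4R|\widehat H(\xi)|+|H(1)|$. For $|\xi|>4R$ we rotate the half-line about $\eta=1$ by $30^\circ$, to the side where $e^{-i\xi\eta}$ decays. In this sector $\operatorname{Re}\eta^2\ge|\eta|^2/2$, so $|H'|\le C\sigma^{-1/2}be^{R|\eta|}$. Hence $|\widehat{H'}(\xi)|\le C\sigma^{-1/2}b/|\xi|$. Now \eqref{bern} follows from Plancherel's theorem.

The second estimate is
\begin{equation}\label{cacc}
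\|\eta^{-1}\partial_eU\|^2+\|\eta^{-1}\partial_vU\|^2\le C\|\ell U\|^2+O(\tau).
\end{equation}
Let the subscripts $e$, $v$ denote derivatives in $e^j$, $v^j$ for a fixed $j$. By \eqref{borel},
\[
\partial_\eta|U_e|^2=\operatorname{Re}\,i\big((U\bar U_e)_v-(U\bar U_v)_e\big).
\]
Multiply this by $p=\int_\eta^\infty\omega\eta^{-2}\d\eta$ and integrate. We have $p\le\omega/\eta$ and $\sigma\partial_\sigma p=p-\omega/\eta$, so
\[
|\partial_zp|\le C\ell\omega/\eta,\qquad|\partial_z\partial_\eta p|\le C\ell(1+\sigma^2\eta^2)\omega/\eta^2 .
\]
Move the outer derivatives to $p$. In the term $p_eU\bar U_v$ substitute $\bar U_v=i\partial_\eta\bar U_e$ and integrate by parts in $\eta$. This gives
\[
\|\eta^{-1}U_e\|^2\le C\|\eta^{-1}U_e\|\big(\|\ell U\|+\|\ell\partial_\eta U\|+\|\ell\sigma^2\eta U\|\big)+O(\tau).
\]
By \eqref{bern} with $G=U$, we obtain the bound for $\partial_eU$ in \eqref{cacc}. The bound for $\partial_vU$ follows from \eqref{borel} and \eqref{bern} with $G=U_e/\eta$.

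We now use the first equation in \eqref{borel}, with a multiplier of Morawetz type. Let $\varphi=\log\sigma$ and $\mathcal M=(E\varphi)-i\eta^{-1}T$. Since $T\varphi=0$, the operator $\mathcal M$ is symmetric and commutes with functions of $\sigma$ and $\eta$. We have
\begin{gather*}
[\mathcal L,\omega]=-(1+4\sigma^2\eta^2)\omega\mathcal M,\\
[\mathcal L,\mathcal M]=\eta^{-2}T^2+(E^2\varphi)-i(TE\varphi)\partial_\eta-i\eta^{-1}[E,T].
\end{gather*}
Since $\mathcal L$ is formally skew-symmetric and $\mathcal LU=0$, the integral of $\mathcal L(\omega\mathcal MU)\bar U$ with respect to $\d z\,\d\eta$ reduces to a boundary term. Therefore
\begin{multline*}
\|\mathcal MU\|^2+\|\eta^{-1}TU\|^2\le\iint(E^2\varphi)|U|^2\omega\\
+\|U\|\big(\|(TE\varphi)\partial_\eta U\|+\|\eta^{-1}[E,T]U\|\big)+O(\tau).
\end{multline*}
The left side is at least $\frac12\|(E\varphi)U\|^2$. On the right, $|TE\varphi|\le C\ell$, and $E^2\varphi\le\frac14(E\varphi)^2+C\ell$ because $\d\ell/\d Z\le\ell^2/4$. Also $E\varphi\ge c\ell$ and $\ell\ge\Lambda$. Using \eqref{bern} and \eqref{cacc}, we arrive at
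\[
\|\ell U\|^2\le C\Lambda^{-1}\|\ell U\|^2+O(\tau).
\]
Fix $\Lambda$ large. Then $\|U\|^2=O(\tau)$. The weight $\omega$ is bounded from below, uniformly in $\tau$, for $0\le Z\le c_1/2$ and $1\le\eta\le\tau$. Since $U(z,-\eta)=\overline{U(z,\eta)}$, we conclude that
\[
\int_{-\tau}^{\tau}\int_{Z<c_1/2}|U|^2\,\d z\,\d\eta=O(\tau),\qquad\tau\to\infty .
\]

\medskip
\textit{Step 3. Conclusion.} By Step 2, $U$ has a Fourier transform in $\eta$. It is a distribution $\widehat U(z,\xi)$ on $\{Z<c_1/2\}\times\mathbb R$, supported in $\mathcal K\times\mathbb R$, and by \eqref{borel} it solves the real transport equation
\[
(\xi T+E)\widehat U=0 .
\]
So its support is invariant under the flow of $\xi T+E$, along which $\xi$ is constant. On $\mathcal K$ we have $(\xi T+E)Z=EZ\ge c$. A backward trajectory starting in the support would therefore stay in a compact subset of $\mathcal K$ for all time, and $Z$ would tend to $-\infty$ along it. This is impossible. Hence $U=0$ on $\{Z<c_1/2\}$. Setting $\eta=0$, we get $(e\cdot\partial_v)^2u=0$ near $z_0$ for all $e$ in an open set, so $\partial_v^2u=0$ there. This proves Proposition~\ref{pr_1}.

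\end{document}
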